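# Finite automorphic loops are nilpotent modulo the middle nucleus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jedlička, Kinyon and Vojtěchovský proved that commutative automorphic loops of odd prime power order are centrally nilpotent. We prove that every finite automorphic loop is centrally nilpotent modulo its middle nucleus, with no assumption of commutativity and none on the order. We deduce that an automorphic loop of order $p^n$, $p$ odd, is centrally nilpotent if and only if each conjugation $T_x$ has $p$-power order. It also follows that every finite simple automorphic loop is a group, and that the Lagrange, Cauchy and Sylow existence theorems hold in all finite automorphic loops.

## 1. Introduction

A loop $Q$ is *automorphic* if its inner mappings are automorphisms. Its *middle nucleus*
$$N_\mu(Q)=\{a\in Q:(xa)y=x(ay)\text{ for all }x,y\in Q\}$$
is then a normal subloop, and it is a group. Conjugation by $x$ is the map $T_x:y\mapsto x\backslash(yx)$.

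### Previous results

Jedlička, Kinyon and Vojtěchovský [JKV] proved that finite commutative automorphic $p$-loops, $p$ odd, are centrally nilpotent. They constructed automorphic loops of order $p^3$ with trivial nucleus for every prime $p$. They also asked whether an automorphic $p$-loop can have trivial middle nucleus [JKV, Problem 6.3].

Csörgő [C] showed that the loops in their theorem have $p$-groups as multiplication groups. Greer [Gr] extended the theorem to a larger class of commutative loops, the Γ-loops. He also proved that finite commutative automorphic loops have Sylow and Hall subloops.

Beyond the commutative odd case, the best general results we know concern solvability.

* Automorphic loops of odd order are solvable and satisfy the Lagrange and Cauchy theorems (Kinyon, Kunen, Phillips and Vojtěchovský [KKPV]).
* Finite commutative automorphic loops and automorphic $2$-loops are solvable (Grishkov, Kinyon and Nagy [GKN]). The proof depends on the classification of finite simple groups.

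The existence of a nonassociative finite simple automorphic loop is described in [GKN] as the outstanding open problem of the subject. Such a loop would have order at least $4096$ (see [JKNV, V]), and its multiplication group would have nonregular socle [KKPV].

### New results

**Theorem A.** *If $Q$ is a finite automorphic loop, then $Q/N_\mu(Q)$ is centrally nilpotent.*

The examples of [JKV] show that the middle nucleus cannot be replaced here by the nucleus or the center. We also determine when $Q$ itself is nilpotent.

**Theorem B.** *Let $Q$ be a finite automorphic loop.*

1. *If $|Q|$ is a power of an odd prime $p$, then $Q$ is centrally nilpotent if and only if every $T_x$ has $p$-power order.*
2. *If $|Q|$ is a power of $2$, then $Q$ is centrally nilpotent if and only if all the maps $T_x$ and $y\mapsto x^2\backslash(x(xy))$ have $2$-power order.*
3. *In general, $Q$ is centrally nilpotent if and only if all its $2$-generated subloops are.*

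The main theorem of [JKV] is the special case of B(1) in which every $T_x$ is the identity.

**Corollary C.** *Let $Q\ne1$ be a finite automorphic loop.*

1. *$N_\mu(Q)\neq1$.*
2. *If $Q$ is simple, then $Q$ is a group.*
3. *The order of every subloop divides $|Q|$.*
4. *For every prime $p$ dividing $|Q|$, the loop $Q$ has a Sylow $p$-subloop and an element of order $p$.*

Part (1) answers [JKV, Problem 6.3], and part (2) settles the problem of finite simple automorphic loops.

The proofs rest on the following theorem, which needs no finiteness. Here $P'$ is the least normal subloop of $P$ whose quotient is an abelian group.

**Theorem D.** *Let $Q$ be any automorphic loop.*

1. *If $P$ is a $2$-generated subloop, then $(xa)s=x(as)$ for all $x\in Q$, $a\in P'$ and $s\in P$.*
2. *If $Q$ is $3$-generated, then $Q/N_\mu(Q)$ is a commutative Moufang loop.*

We prove D(1) in Section 3. In Section 4 we use it to obtain two Engel-type identities for $Q/N_\mu(Q)$. Sections 5–7 show that a finite automorphic loop satisfying these identities is nilpotent. Neither computation nor the classification of finite simple groups is used.

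## 2. Preliminaries

Throughout, $Q$ is an automorphic loop, maps act on the left, and a *nilpotent* loop means a centrally nilpotent one. Put $L_x(y)=xy=R_y(x)$. Let $G=\operatorname{Mlt}Q$ be generated by all $L_x,R_x$, and let $H=\operatorname{Inn}Q$ be the stabilizer of $1$ in $G$. It contains
$$L_{x,y}=L_{xy}^{-1}L_xL_y,\qquad R_{x,y}=R_{xy}^{-1}R_yR_x,\qquad T_x=L_x^{-1}R_x,\qquad M_{x,y}=R_y^{-1}L_x^{-1}R_yL_x,$$
and is generated by the first three families. A subloop is normal exactly when it is $H$-invariant. The $G$-invariant equivalence relations on $Q$ are exactly its congruences [B].

We use these basic facts (see also [KKPV, §2]).

* $Q$ is power-associative, and for each $x$ all the maps $L_{x^i},R_{x^j}$ commute. In particular $Q$ is flexible: $(xy)x=x(yx)$ [BP].
* Inversion $J:x\mapsto x^{-1}$ is an antiautomorphism [JKNV]. Hence $J$ normalizes $G$, centralizes $H$, and $R_{x,y}=L_{y^{-1},x^{-1}}$. So $H$ is generated by the $L_{x,y}$ and $T_x$.

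We also use four classical theorems.

* **Albert** [A]. For any loop $X$, $Z(X)\cong Z(\operatorname{Mlt}X)$. By induction, a finite loop with nilpotent multiplication group is nilpotent.
* **Bruck–Slaby** [B, Ch. VIII]. Finitely generated commutative Moufang loops are nilpotent.
* **Zorn** [Hu, III.6]. Finite Engel groups are nilpotent.
* **Baer** [I, Ch. 2]. If an element of a finite group generates a nilpotent subgroup with each of its conjugates, then it lies in the Fitting subgroup.

For a subloop $S$, put $G(S)=\langle L_s,R_s:s\in S\rangle\le G$. For $y\in Q$, put
$$C_y=G(\langle y\rangle)\cap H.$$
Elements of $C_y$ fix $y$ and commute with every automorphism that fixes $y$. Examples are $T_y$ and $L_{y,y}$.

We write $(x,y,z)=1$ to mean $(xy)z=x(yz)$, and use the same notation for subsets.

**Lemma 2.1.**

(a) *If $g,h\in G$ agree at $1$, then the set on which they agree is a subloop.*

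(b) *If $(X,Y,Z)=1$, then $(\langle X\rangle,\langle Y\rangle,\langle Z\rangle)=1$ and $(Z,Y,X)=1$. If $X$ and $Y$ commute elementwise, then so do $\langle X\rangle$ and $\langle Y\rangle$.*

(c) *If $yz=zy$ and $(y,z,z)=(z,y,y)=1$, then $\langle y,z\rangle$ is an abelian group.*

*Proof.* The set in (a) is the fixed set of the automorphism $h^{-1}g$. For (b), apply (a) to one variable at a time. The reversal follows by applying $J$ and then passing from inverses to the subloops they generate. Part (c) follows from (b) and flexibility. ∎

## 3. Two-generated subloops

For $x,e,y\in Q$, choose $g\in G$ with $g(1)=e$ and define
$$[x,e,y]=g\big(g^{-1}(x)\cdot g^{-1}(y)\big).$$
This is independent of $g$ because $H\le\operatorname{Aut}Q$, and $G$ preserves this ternary operation. The construction goes back to Kikkawa's homogeneous systems [K]. We have
$$[x,1,y]=xy,\quad [x,x,y]=y,\quad [x,y,y]=x,\quad [1,e,y]=e^{-1}y,\quad [x,e,1]=xe^{-1}.\tag{3.1}$$
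For the last two formulas, take $g=L_e$ and $g=R_e$ respectively, and use that translations by powers of $e$ commute.

The map $y\mapsto[x,e,y]$ is a $G$-conjugate of a translation, so it lies in $G$. Let $m(x,y)$ be the map $e\mapsto[x,e,y]$. Then
$$g\,m(x,y)\,g^{-1}=m(g(x),g(y))\qquad(g\in G).\tag{3.2}$$
Since $m(1,y)=R_yJ$ and $G$ is transitive, every $m(x,y)$ is a permutation in the coset $GJ$.

For $s\in Q$, define an equivalence relation on $Q$ by
$$u\sim_s v\iff L_u^{-1}m(u,s)=L_v^{-1}m(v,s).$$
Put $F_{u,v}(s)=m(v,s)\,m(u,s)^{-1}\in G$. Since $m(u,1)=L_uJ$, we have $F_{u,v}(1)=L_vL_u^{-1}$. Therefore
$$u\sim_sv\iff F_{u,v}(s)=F_{u,v}(1).$$
By (3.2),
$$gF_{u,v}(s)g^{-1}=F_{g(u),g(v)}(g(s))\qquad(g\in G).\tag{3.3}$$
For a subloop $S$, write $u\sim_Sv$ if $u\sim_sv$ for all $s\in S$. Equivalently, $F_{u,v}$ is constant on $S$.

**Lemma 3.1.**

(a) *For fixed $u,v$, the set $\{s:u\sim_sv\}$ is a subloop.*

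(b) *The relation $\sim_S$ is $G(S)$-invariant.*

(c) *For $u,v\in S$, we have $u\sim_Sv$ if and only if $(Q,u\backslash v,S)=1$.*

*Proof.* (a) The condition says that $[v,e,s]=F_{u,v}(1)([u,e,s])$ for every $e$. For fixed $e$, the two sides, as functions of $s$, are elements of $G$ that agree at $1$. Apply Lemma 2.1(a).

(b) This follows from (3.3), since $G(S)$ permutes $S$.

(c) By (b), we may replace $(u,v)$ by $(1,a)$, where $a=u\backslash v$. The relation $1\sim_sa$ says that $[a,e,s]=a(e^{-1}s)$ for all $e$. Put $x=e^{-1}$ and evaluate the left side using $g=L_x^{-1}$. The condition becomes
$$(xa)(xs)=x(a(xs))\quad\text{for all }x\in Q.$$
Since $(x,a,x)=1$, Lemma 2.1(b) shows that $(x,a,xs)=1$ is equivalent to $(x,a,s)=1$. ∎

**Lemma 3.2.** *For all $u,y,z\in Q$:*

(a) *$u\sim_y\theta(u)$ for every $\theta\in C_y$;*

(b) *$y/z\sim_y yz^{-1}$.*

*Proof.* Fix $y$ and put $\kappa_u=L_u^{-1}m(u,y)\in GJ$, so that $u\sim_yv$ means $\kappa_u=\kappa_v$. By (3.1), $\kappa_u$ interchanges $1$ and $y$. Hence $\psi_u=\kappa_1^{-1}\kappa_u$ lies in $H$ and fixes $y$.

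Let $\varphi\in H$ fix $y$. By (3.2), $\varphi\kappa_u\varphi^{-1}=\kappa_{\varphi(u)}$. In particular $\varphi$ commutes with $\kappa_1$. If $\varphi$ also commutes with $\psi_u$, then it commutes with $\kappa_u$, and so $u\sim_y\varphi(u)$. Taking $\varphi=\theta\in C_y$ proves (a).

We may also take $\varphi=\psi_u$. Since $\kappa_u(u)=u\backslash y$ and $\kappa_1^{-1}(w)=(w/y)^{-1}$, this gives
$$u\sim_y\big((u\backslash y)/y\big)^{-1}.$$
With $u=y/z$ we obtain $y/z\sim_y(z/y)^{-1}=y^{-1}\backslash z^{-1}$. Finally, $L_yL_{y^{-1}}\in C_y$ maps $y^{-1}\backslash z^{-1}$ to $yz^{-1}$, so (b) follows from (a). ∎

**Proof of Theorem D(1).** Let $P=\langle y,z\rangle$. By Lemma 3.1(b), the restriction of $\sim_P$ to $P$ is a congruence. By Lemma 3.1(a), $\sim_P$ is the intersection of $\sim_y$ and $\sim_z$.

The map $L_yR_y^{-1}\in C_y$ sends $zy$ to $yz$, so $zy\sim_yyz$. By symmetry $zy\sim_zyz$. Thus $zy\sim_Pyz$.

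The map $R_{z^{-1}}R_z\in C_z$ sends $y/z$ to $yz^{-1}$, so $y/z\sim_zyz^{-1}$. With Lemma 3.2(b), this gives $y/z\sim_Pyz^{-1}$.

In the quotient $P/{\sim_P}$ we therefore have $yz=zy$ and $(y,z^{-1},z)=1$, whence $(y,z,z)=1$. By symmetry $(z,y,y)=1$ there too. By Lemma 2.1(c), the quotient is an abelian group. So $1\sim_Pa$ for all $a\in P'$, and Lemma 3.1(c) gives $(Q,P',P)=1$. ∎

## 4. Two Engel identities

Let $\theta\in C_y$ and $w\in Q$. Then $\theta$ restricts to an inner mapping of $\langle w,y\rangle$, so $w\backslash\theta(w)\in\langle w,y\rangle'$. By Theorem D(1),
$$\big(Q,\;w\backslash\theta(w),\;\langle w,y\rangle\big)=1,\qquad\text{that is,}\qquad w\sim_{\langle w,y\rangle}\theta(w).\tag{4.1}$$

**Lemma 4.1 (exchange).** *Let $\theta\in C_y$. If $(Q,x\backslash\theta(x),z)=1$, then $(Q,z\backslash\theta(z),x)=1$.*

*Proof.* Put $S=\langle x,y,z\rangle$. The hypothesis and (4.1) give $(Q,x\backslash\theta(x),S)=1$, so $x\sim_S\theta(x)$. Applying $L_{\theta(z)}\in G(S)$, we get
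$$\theta(z)x\sim_S\theta(z)\theta(x)=\theta(zx).$$
Also $zx\sim_{zx}\theta(zx)$ by (4.1). Since $zx\in S$, it follows that $zx\sim_{zx}\theta(z)x$, that is,
$$F_{zx,\,\theta(z)x}(zx)=F_{zx,\,\theta(z)x}(1).$$
Applying (3.3) with $g=R_x^{-1}$ gives
$$F_{z,\theta(z)}(z)=F_{z,\theta(z)}(x^{-1}).$$
By (4.1), $F_{z,\theta(z)}$ is constant on $\langle y,z\rangle$. Thus the subloop $\{s:z\sim_s\theta(z)\}$ contains $y$, $z$ and $x^{-1}$. Hence $z\sim_S\theta(z)$, and Lemma 3.1(c) finishes the proof. ∎

**Proposition 4.2.** *For every automorphic loop $Q$, the quotient $Q/N_\mu(Q)$ satisfies the following identities in $y$ and $z$:*
$$T_y(T_c(y))=T_c(y),\quad\text{where }c=z\backslash T_y(z),\tag{E1}$$
$$L_{y,y}(M_{z,y}(y))=M_{z,y}(y).\tag{E2}$$

*Proof.* Fix $y$, and consider the subloop $A=\{a:(Q,a,y)=1\}$. Suppose that $k\in H$ satisfies $k(A)=A$, and put $u=k(y)$. Applying $k$ to $(Q,A,y)=1$ gives $(Q,A,u)=1$.

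Let $\theta\in C_y$ and $x\in Q$. By (4.1), $x\backslash\theta(x)\in A$, so $(Q,x\backslash\theta(x),u)=1$. Lemma 4.1 gives $(Q,u\backslash\theta(u),x)=1$. Since $x$ was arbitrary,
$$u\backslash\theta(u)\in N_\mu(Q).$$

For (E1), take $\theta=T_y$ and $k=T_c$. This $k$ preserves $A$ because $c\in A$ by (4.1). For (E2), take $\theta=L_{y,y}$ and $k=M_{z,y}$, which fixes $A$ pointwise. ∎

## 5. Three-generated loops

**Proof of Theorem D(2).** Let $(x,y,z)$ be any generating triple of $Q$, and let $a\in\langle y,z\rangle'$. Then $(u,a,v)=1$ for all $u,v\in\{x,y,z\}$. This is flexibility if $u=v=x$, and otherwise it follows from Theorem D(1) and reversal. By Lemma 2.1(b), $a\in N_\mu(Q)$.

We now work in $\bar Q=Q/N_\mu(Q)$. Call a triple *good* if it is the image of a generating triple of $Q$. Goodness is preserved by permuting the entries, inverting an entry, or multiplying one entry by another. We have shown that any two entries of a good triple generate an abelian group. In particular $\bar Q$ is commutative.

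The rest is a variant of Osborn's theorem [O] that commutative diassociative automorphic loops are Moufang, with diassociativity known only for these pairs.

*Step 1.* If $q$ is an entry of a good triple, each $L_{q^i,q^j}$ fixes all three entries and so is trivial. Hence $L_{q^n}=L_q^n$ for all $n\in\mathbb Z$.

Let $b,q$ be two entries of a good triple. Then $L_{b,q}$ and $L_{q,b}$ fix $\langle b,q\rangle$ pointwise, so they commute with translations by its elements. Conjugating by $J$ gives
$$L_{b,q}=L_{b^{-1},q^{-1}}=L_{bq}L_b^{-1}L_q^{-1}=L_{bq}L_{q,b}^{-1}L_{bq}^{-1}=L_{q,b}^{-1}.\tag{5.1}$$
With $s=(bq)^{-1}$, conjugation by $L_s$ also gives
$$L_{b,q}=L_sL_bL_q=L_bL_qL_s=L_{q,s}.\tag{5.2}$$

*Step 2.* Let $(q,s,a)$ be good. Put $b=(qs)^{-1}$ and $t=sa$, so that $a=(bq)t$. Both $(q,b,a)$ and $(q,t,a)$ are good. We compute
$$L_{b,q}(a)=(bq)\,L_{b,q}(t)=b(qt),\qquad L_{t,q}(b(qt))=(tq)\,L_{t,q}(b)=t(qb)=a.$$
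By (5.1), $L_{q,t}(a)=L_{b,q}(a)$. By (5.2), this says
$$L_{q,sa}(a)=L_{q,s}(a).\tag{5.3}$$

Applying (5.3) to the good triple $(q,s,aq)$ shows that $L_{q,s(aq)}$ and $L_{q,s}$ agree at $aq$. Both fix $q$, so they agree at $a$. Put $d=L_{q,s}(a)$. The set
$$\{r:L_{q,sr}(a)=d\}=\{r:q((sr)a)=(q(sr))d\}$$
is a subloop by Lemma 2.1(a). It contains $a$ and $aq$, hence $q$.

So $L_{q,sq}$ and $L_{q,s}$ agree at $a$. Both fix $q$ and $s$, so they are equal. Using (5.1), we obtain
$$L_{q(sq)}=L_qL_{sq}L_{q,sq}^{-1}=L_qL_{sq}L_{s,q}=L_qL_sL_q.$$

*Step 3.* Fix a good triple and an entry $q$ of it. By Steps 1 and 2, the equation
$$(q(rq))w=q(r(qw))$$
holds for all $w$ when $r$ is $1$ or an entry of the triple. By Lemma 2.1(a), it holds for all $r$.

Recall that the *autotopisms*, the triples $(f,g,h)$ of permutations with $f(r)g(w)=h(rw)$, form a group. We have shown that $(L_q^2,L_q^{-1},L_q)$ is an autotopism. By commutativity so is $(L_q^{-1},L_q^2,L_q)$, and hence so is their product $(L_q,L_q,L_q^2)$.

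The elements $g\in\operatorname{Mlt}\bar Q$ occurring in an autotopism $(g,g,h)$ form a subgroup containing $\operatorname{Inn}\bar Q$. Since $L_uL_v=L_{uv}L_{u,v}$, the elements $u$ for which $L_u$ lies in this subgroup form a subloop. This subloop contains our good triple, so it is $\bar Q$.

Thus for each $u$ there is $h$ with $(ur)(uw)=h(rw)$ for all $r,w$. Setting $w=1$ gives $h(r)=(ur)u$. Therefore $(ur)(wu)=(u(rw))u$, which is the Moufang identity. ∎

## 6. The action on the middle nucleus

The first lemma is due to Shchukin (see the discussion at the end of [JKV]). We include a proof.

**Lemma 6.1.** *If $Q$ is nilpotent, then $G$ is nilpotent.*

*Proof.* Put $Z=Z(Q)$. The group $L_Z=\{L_z:z\in Z\}$ is central in $G$. An element of the kernel of $G\to\operatorname{Mlt}(Q/Z)$ has the form $L_z\varphi$, where $z\in Z$, $\varphi\in H$, and $\varphi(x)\in xZ$ for all $x$. Then $\varphi L_x\varphi^{-1}=L_{\varphi(x)}\in L_xL_Z$, and likewise for $R_x$. So the kernel lies in the second center of $G$. Induct on the class of $Q$. ∎

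For the rest of this section, put $N=N_\mu(Q)$, and let $Z(N)$ be the center of the group $N$.

**Lemma 6.2.**

(a) *For $y\in Q$ and $a,b\in N$, we have $(a,y,b)=1$ and $T_{ya}(b)=a^{-1}T_y(b)a$.*

(b) *Suppose $\varphi\in H$ acts trivially on $Q/N$. Then $\varphi$ commutes on $N$ with every $L_{x,y}$, and commutes on $Z(N)$ with every element of $H$.*

*Proof.* (a) Put $b'=T_y^{-1}(b)\in N$. Then
$$a(yb)=a(b'y)=(ab')y=y\,T_y(ab')=y(T_y(a)b)=(yT_y(a))b=(ay)b.$$
Consequently $b(ya)=(by)a=y(T_y(b)a)=(ya)(a^{-1}T_y(b)a)$.

(b) For $a\in N$ we have $L_{xa}=L_xL_a$. With $\lambda=L_{x,y}$,
$$L_xL_{ya}=L_{xy}\lambda L_a=L_{xy}L_{\lambda(a)}\lambda=L_{(xy)\lambda(a)}\lambda=L_{x(ya)}\lambda.$$
Thus $L_{x,ya}=L_{x,y}$. Next,
$$L_{xa,y}=L_{x(ay)}^{-1}L_xL_aL_y=L_{x,ay}L_{a,y}.$$
Here $L_{x,ay}=L_{x,y}$ because $ay\in yN$, and $L_{a,y}$ is trivial on $N$ by (a). So $L_{x,y}|_N$ depends only on the cosets $xN$ and $yN$. By (a), $T_y|_{Z(N)}$ depends only on $yN$. Now use $\varphi L_{x,y}\varphi^{-1}=L_{\varphi(x),\varphi(y)}$ and $\varphi T_y\varphi^{-1}=T_{\varphi(y)}$. ∎

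Suppose $Q$ is finite and $V\le Z(N)$ is a minimal normal subloop of $Q$. Then $V$ is an elementary abelian $p$-group for some prime $p$, and $H$ acts irreducibly on it. We write $V$ additively and put $\alpha(x,y)=L_{x,y}|_V$.

**Proposition 6.3.** *In this situation, suppose that $Q/N$ is nilpotent and that every $T_x$ is unipotent on $V$.*

(a) *Every $T_x$ is trivial on $V$, and for $x,y\in Q$ and $v,w\in V$,*
$$(xv)(yw)=(xy)\cdot\big(\alpha(x,y)(v+w)\big).\tag{6.1}$$

(b) *If every $\alpha(x,x)$ is unipotent, then $V\le Z(Q)$.*

(c) *If $p$ is odd and $x$ has $p$-power order, then $\alpha(x,x)$ is unipotent.*

*Proof.* By Lemma 6.2(b), the group induced by $H$ on $V$ is a central extension of a quotient of $\operatorname{Inn}(Q/N)$. It is therefore nilpotent, by Lemma 6.1. Its Sylow $p$-subgroup is normal and fixes a nonzero vector, so is trivial by irreducibility. Hence *every element of $H$ that is unipotent on $V$ is trivial on $V$.*

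(a) In particular every $T_x$ is trivial on $V$, so elements of $V$ commute with all elements of $Q$. Since $V\le N$, we get $(xv)(yw)=x((yw)v)=x(y(v+w))$, which is (6.1).

We need two consequences. First, $(yv)x=x\,T_x(yv)=x(T_x(y)v)$ gives $\alpha(y,x)=\alpha(x,T_x(y))$. Since $L_{x,T_x(y)}=T_xL_{x,y}T_x^{-1}$, it follows that
$$\alpha(y,x)=\alpha(x,y).$$
Second, put $\beta(x,y)=\alpha(x,y)^{-1}-1\in\operatorname{End}V$. Solving $(xv)\cdot L_{v,x}(y)=(xy)v$ by means of (6.1) gives $L_{v,x}(y)=y\cdot(\beta(x,y)v)$. As $L_{v,x}$ is an automorphism, (6.1) yields
$$\beta(x,yz)=\alpha(y,z)\big(\beta(x,y)+\beta(x,z)\big).\tag{6.2}$$

(b) Now $\beta(x,x)=0$ for all $x$. Fix $y,z$, and put $t=yz$ and $\gamma=\alpha(y,z)$. By (6.2) and symmetry,
$$\beta(y,t)=\beta(z,t)=1-\gamma,\qquad 0=\beta(t,t)=2\gamma(1-\gamma).$$
If $p$ is odd, then $\gamma=1$.

Suppose $p=2$. The first equations then say that
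$$\alpha(yz,y)=\alpha(yz,z)=\alpha(y,z)^{-1}\qquad\text{for all }y,z.\tag{6.3}$$
Using (6.3) twice gives $\alpha(yt,t)=\alpha(y,t)^{-1}=\gamma$.

On the other hand, $yt=y^2L_{y,y}(z)=y^2(za)$ for some $a\in\langle y,z\rangle'$. By (6.2), $\beta(x,y^2)=0$ for all $x$. By Theorem D(1) and reversal, $\beta(s,a)=0$ for all $s\in\langle y,z\rangle$. Two applications of (6.2) now give
$$\beta(t,yt)=\beta(t,za)=\beta(t,z).$$
So $\alpha(yt,t)=\gamma^{-1}$ by (6.3). Thus $\gamma^2=1$. In characteristic $2$ this makes $\gamma$ unipotent, so again $\gamma=1$.

All generators of $H$ therefore fix $V$ pointwise, which means that $V\le Z(Q)$.

(c) Put $b_n=\beta(x,x^n)$ and $b=b_1$. These endomorphisms commute, $b_0=0$, and (6.2) gives
$$(1+b_n)b_{n+1}=b_n+b.$$
(Fractional linear recurrences of this kind occur in Drápal's work [D].) Adjoin an element $\varepsilon$ with $\varepsilon^2=b$ to the commutative $\mathbb F_p$-algebra generated by the $b_n$, and write $(1+\varepsilon)^n=c_n+s_n\varepsilon$. Then $c_{n+1}=c_n+bs_n$ and $s_{n+1}=c_n+s_n$.

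We claim that $c_nb_n=bs_n$. This holds for $n=0$. If it holds for $n$, then $c_{n+1}=c_n(1+b_n)$, so
$$c_{n+1}b_{n+1}=c_n(b_n+b)=bs_{n+1}.$$

Let $q$ be the order of $x$. Since $q$ is a power of the odd prime $p$, we have $(1+\varepsilon)^q=1+b^{(q-1)/2}\varepsilon$. Also $b_q=0$. Hence $b^{(q+1)/2}=bs_q=0$, and $\alpha(x,x)=(1+b)^{-1}$ is unipotent. ∎

## 7. Proof of Theorem A

By Proposition 4.2, it suffices to show that *a finite automorphic loop $Q$ satisfying (E1) and (E2) is nilpotent.* These identities pass to subloops and quotients.

**The $3$-generated case.** We induct on $|Q|$. Put $N=N_\mu(Q)$. By Theorem D(2) and the Bruck–Slaby theorem, $Q/N$ is nilpotent. So we may assume $N\ne1$.

In the group $N$, identity (E1) says that $y$ commutes with $c^{-1}yc$, where $c=z^{-1}y^{-1}zy$. This is the $3$-Engel law, so $N$ is nilpotent by Zorn's theorem. Thus $Z(N)$ is a nontrivial normal subloop of $Q$. Choose a minimal normal subloop $V\le Z(N)$.

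Let $y\in Q$ and $v\in V$, and put $\tau=T_y|_V$. In (E1) take $z=v$, so that $c=(\tau-1)v$. Since $yc=\tau^{-1}(c)\,y$, we have $T_c(y)=wy$ with $w=(\tau^{-1}-1)c$. Then (E1) says that $\tau w=w$, that is,
$$(\tau-1)(\tau^{-1}-1)(\tau-1)v=0.$$
So every $T_y$ is unipotent on $V$, and Proposition 6.3 applies.

Next put $\gamma=\alpha(y,y)$. The element $u=M_{v,y}(y)$ is determined by $v(uy)=(vy)y$. By (6.1), $u=y\cdot((1-\gamma^{-1})v)$. Then (E2) says that
$$(\gamma-1)(1-\gamma^{-1})v=0.$$
So $\gamma$ is unipotent. By Proposition 6.3(b), $V\le Z(Q)$. By induction $Q/V$ is nilpotent, hence so is $Q$.

**The general case.** Let $S$ be a $3$-generated subloop. By the first case and Lemma 6.1, $\operatorname{Mlt}S$ is nilpotent. An element of the kernel of the restriction map $G(S)\to\operatorname{Mlt}S$ is an automorphism of $Q$ fixing $S$ pointwise, so it commutes with $L_s$ and $R_s$ for all $s\in S$. This kernel is therefore central, and $G(S)$ is nilpotent.

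Let $x\in Q$ and $g\in G$. Write $g=L_u\varphi$ with $\varphi\in H$. Both $L_x$ and
$$gL_xg^{-1}=L_uL_{\varphi(x)}L_u^{-1}$$
lie in the nilpotent group $G(\langle x,\varphi(x),u\rangle)$. By Baer's theorem, $L_x$ lies in the Fitting subgroup of $G$. The same argument applies to $R_x$. Hence $G$ is nilpotent, and so is $Q$ by Albert's theorem. ∎

## 8. Consequences

Throughout this section, $N=N_\mu(Q)$.

**Proof of Corollary C(1)–(3).** If $N=1$, then $Q$ is nilpotent by Theorem A, so $1\ne Z(Q)\le N$, a contradiction. This proves (1). If $Q$ is simple, it follows that $Q=N$ is a group.

By Theorem A, $Q$ has a normal series whose factors are groups. Intersecting it with a subloop $S$ gives a normal series of $S$ whose factors embed in those groups. Hence $|S|$ divides $|Q|$. ∎

**Proof of Theorem B.** The condition in (3) is clearly necessary. If $Q$ is nilpotent of order $p^n$, then by Lemma 6.1, $G$ is a nilpotent transitive group of degree $p^n$, hence a $p$-group. So the conditions in (1) and (2) are necessary too.

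For sufficiency we induct on $|Q|>1$, noting that each condition passes to quotients. We know that $N\ne1$ and that $Q/N$ is nilpotent. The group $N$ is nilpotent: it is a $p$-group in cases (1) and (2), and Zorn's theorem applies in case (3). Choose a minimal normal subloop $V\le Z(N)$. By Proposition 6.3(b), it is enough to show that all $T_x$ and $L_{x,x}$ are unipotent on $V$.

In case (2) this is immediate. In case (1) it is immediate for $T_x$. Since $x$ has $p$-power order by Corollary C(3), it then holds for $L_{x,x}$ by Proposition 6.3(c).

In case (3), let $\theta\in\{T_x,L_{x,x}\}$ and $v\in V$. Then $\theta$ induces an inner mapping of the nilpotent loop $\langle x,v\rangle$, so it acts trivially on each factor of the upper central series of that loop. Hence $(\theta-1)^kv=0$ for some $k$, as required. ∎

**Proof of Corollary C(4).** By C(3), a nontrivial Sylow $p$-subloop contains an element of order $p$. So we need only prove that Sylow $p$-subloops exist.

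Let $Q$ be a counterexample of least order. No proper subloop of $Q$ has index prime to $p$. If $W\ne1$ is normal, then taking the preimage of a Sylow $p$-subloop of $Q/W$ shows that
$$|Q/W|\text{ is a power of }p,\quad\text{and hence }|W|\text{ is not}.\tag{8.1}$$

We use a Frattini argument. Let $U\ne1$ be a Sylow subgroup of $N$, chosen for the prime $p$ if $p$ divides $|N|$. By Lemma 6.2(b), $L_{x,y}$ commutes on $N$ with all inner automorphisms of $N$. It therefore maps $U$ into the nilpotent group $UZ(N)$, and hence onto $U$. The same holds for $R_{x,y}=L_{y^{-1},x^{-1}}$, while $M_{x,y}$ is trivial on $N$. From
$$T_{xy}=L_{x,y}\,T_y\,M_{x,y}\,T_x\,R_{x,y}^{-1}$$
we see that $S=\{x:T_x(U)=U\}$ is closed under multiplication. Being finite, it is a subloop.

By Lemma 6.2(a) and Sylow's theorem in $N$, the subloop $S$ meets every coset of $N$. So its index in $Q$ is the index of the normalizer of $U$ in $N$, which is prime to $p$. Thus $S=Q$, and $U$ is normal in $Q$. By (8.1) and the choice of $U$, the prime $p$ does not divide $|N|$. Applying (8.1) to a minimal normal subloop inside $Z(U)$ shows that $N$ itself is abelian and minimal normal.

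Since $Q$ is not a group, $Q/N$ is a nontrivial nilpotent loop of $p$-power order. Choose $z$ such that $zN$ is central of order $p$. Replacing $z$ by a power, we may assume that $z$ has order $p$.

Suppose $C_z$ acts trivially on $N$. By Lemmas 2.1(b) and 6.2(a), the normal subloop $\langle z\rangle N$ is then an abelian group. Its Sylow $p$-subgroup $\langle z\rangle$ is normal in $Q$, contrary to (8.1).

So some $\theta\in C_z$ is nontrivial on $N$. It is trivial on $Q/N$, because $zN$ is central. By Lemma 6.2(b), its fixed points in $N$ form a normal subloop of $Q$, which must be trivial. Hence $\theta-1$ is invertible on $N$.

For $x\in Q$, write $\theta(x)=xw$ with $w\in N$. Then $\theta(xv)=x(w+\theta(v))$ for $v\in N$, so $\theta$ has exactly one fixed point in each coset $xN$. Its fixed points form a subloop of order $|Q/N|$. This is a Sylow $p$-subloop, a contradiction. ∎

Theorem D and Proposition 4.2 hold for infinite loops, but our proof of Theorem A uses finiteness. We leave open whether $Q/N_\mu(Q)$ is locally nilpotent for every automorphic loop $Q$.
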